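\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[lined,ruled,linesnumbered]{algorithm2e}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Perfect Sampling in Infinite Spin Systems\\ without Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a pure phase of a spin system on $\Z^d$ can be sampled perfectly, in expected time linear in the size of the window, even when it coexists with other phases. This holds for the plus phase of the Ising model in every dimension $d\ge2$ and at every temperature below the critical one, and likewise for the ordered phases of the planar Potts model. It also holds for any phase of any finite-range system that obeys a strong enough Peierls bound, and hence for the stable phases of Pirogov--Sinai theory at low temperature.
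\end{abstract}

\section{Introduction}

A perfect sampler for an infinite spin system returns the spins in any finite window, with exactly the distribution that a Gibbs measure gives them. Van den Berg and Steif~\cite{BS} built such samplers from coupling from the past~\cite{PW}. Anand and Jerrum~\cite{AJ} gave a short recursive algorithm that takes constant expected time per spin, assuming strong spatial mixing and subexponential growth of the graph. The growth assumption has recently been removed, for the hardcore model below the tree threshold~\cite{DT} and under coupling independence~\cite{CI}. All of these algorithms rely on the system forgetting its boundary condition. They therefore stop at the phase transition, if not before.

Our goal is to cross the transition and sample a \emph{chosen} phase when several coexist. Anand and Jerrum raise this question for the low-temperature Ising model, and take a theorem of van den Berg and Steif to rule it out. That theorem, however, concerns finitary codings: rules that commute with translations and compute each spin from independent random variables attached to nearby sites. An algorithm has more freedom. It can use one random number to decide that the queried site lies in no droplet of the opposite phase, of any size, and it can remember the decision. We show that this freedom is enough to recover linear run-time.

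We prove two main results. The first (Corollary~\ref{cor:general}) applies to an arbitrary finite-range system on $\Z^d$ with $q$ spins. If a phase obeys the classical Peierls bound with constant $q^{-C}$, where $C$ depends only on~$d$, then it can be sampled perfectly in constant expected time per spin. No symmetry, monotonicity or translation invariance is needed. The Peierls bound limits the probability of bad events under the measure itself, so it is an average-case condition of the kind asked for in~\cite{AJ}. The result covers the hardcore model at large fugacity and every stable phase of Pirogov--Sinai theory at low temperature. In the plane, the polynomial dependence on $q$ is necessary under the exponential time hypothesis (Theorem~\ref{thm:hard}).

The second result (Theorem~\ref{thm:fk} and Corollary~\ref{cor:ising}) removes the restriction to very low temperatures for the standard ferromagnets. In every dimension $d\geq2$, the plus phase of the Ising model can be sampled perfectly in constant expected time per spin \emph{throughout} the non-uniqueness regime. The same is true of the ordered phases of the planar Potts model below the transition temperature, and of the infinite cluster of supercritical percolation. We do not treat critical points, and our constants are far too large to be practical near them.

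The closest prior work is that of Ferrari, Fern\'andez and Garcia~\cite{FFG}, who sample the contours of the Ising model at sufficiently low temperature. Their work already shows that non-uniqueness need not be fatal, and Saglietti~\cite{Sag} extended it to some Pirogov--Sinai models. De Santis and Maffei~\cite{DM} sample the Potts model with free boundary condition at sufficiently low or high temperature. Finitary codings are known for the random-cluster model~\cite{HS} and for the gradient of the Ising model~\cite{RS}, but they do not tell us which cluster is infinite or which sign is plus. In finite volume, fast samplers are known for polymer models with easily computed weights~\cite{BCP} and for the random-cluster model under spatial mixing~\cite{GS}. For general contour models, Helmuth, Perkins and Regts~\cite{HPR} sample $n$ sites to within error $\delta$ in time $(n/\delta)^{O(\log d)}$, and ask for a run-time close to linear. At low enough temperature, our first result gives exact samples in such regions in expected time $O(n)$.

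Our algorithm follows the lazy recursion of~\cite{AJ}, but it guesses the outermost droplet around a site instead of the spin there. The probability of guessing a droplet is a ratio of partition functions over its whole volume. It can nevertheless be computed in time exponential in the \emph{surface} of the droplet, and the Peierls bound pays for this. Near the critical point there is no such bound for the spins. There we apply the same algorithm to the random numbers driving a coupling from the past, and so learn in constant time that they contain no obstruction surrounding the queried site, however far away.

\section{Spin systems}

Fix $d\ge2$. Distances in $\Z^d$ are measured in the $\ell^\infty$ norm $|\cdot|$. The words \emph{neighbour}, \emph{path} and \emph{connected} refer to the nearest-neighbour lattice. A set is \emph{$*$-connected} if it is connected when all sites at distance~1 are deemed adjacent. For $D\subset\Z^d$ define the \emph{wall} and the \emph{rim} of $D$ by
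\[
S(D)=\{u:\dist(u,D)=1\},\qquad R(D)=\{u\in D: u\text{ has a neighbour outside }D\}.
\]
Every wall site is at distance~1 from a rim site, so $|R(D)|\ge3^{-d}|S(D)|$. We use the following theorem of Kesten, in the form proved by Tim\'ar~\cite{Tim}.

\begin{lem}\label{lem:wall}
If $D$ is finite and $*$-connected, and $H$ is a connected component of $\Z^d\setminus D$, then $S(D)\cap H$ is connected.
\end{lem}

The spins are $0,\dots,q-1$, with $q\ge2$. A \emph{spin system} assigns to each unit cube $c=x+\{0,1\}^d$ a weight $A_c(\sigma_c)\ge0$, which equals~1 when all spins in $c$ are~0. The weights may vary from cube to cube. For finite $\Lambda$, let $\Omega_\Lambda$ be the set of configurations that vanish outside $\Lambda$, and put
\[
Z(\Lambda)=\sum_{\sigma\in\Omega_\Lambda}\prod_cA_c(\sigma_c),\qquad
\mu_\Lambda(\sigma)=\frac1{Z(\Lambda)}\prod_cA_c(\sigma_c).
\]
The phase we wish to sample is the limit $\mu$ of $\mu_\Lambda$ as the box $\Lambda$ grows to $\Z^d$. It is a Gibbs measure whenever it exists, and its existence will follow from our analysis. Any finite-range system, with any feasible configuration as boundary condition, can be put in this form. One groups the sites into blocks, and calls~0 the state of each block in the boundary configuration.

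We charge unit time for an arithmetic operation or comparison, for a uniform sample from $[0,1]$, for evaluating a weight, and for accessing a table indexed by sites. A \emph{linear-time perfect sampler} answers a sequence of queries $v_1,v_2,\dots$ with the spins $\sigma_{v_1},\sigma_{v_2},\dots$ of a single exact sample, and takes expected time $O(n)$ on any fixed sequence of $n$ queries. The sites need not be close to one another. Implied constants may depend on $d$ and on the parameters of the model.

\section{Sketch of the basic algorithm}

In a low-temperature phase, the sites with spin~0 have an infinite component, and the rest of the lattice breaks into finite droplets. A droplet may contain other phases, nested to any depth. Given the droplets, their contents are independent. So the task is to find the droplet covering the queried site~$v$, if there is one.

For a candidate droplet $K$, let $w(K)$ be the probability under $\mu_K$ that no rim site has spin~0. We will see that
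\[
\Prob[K\text{ is a droplet}]=w(K)\cdot\Prob[\text{no site of }S(K)\text{ is covered by a droplet}].
\]
This suggests proposing each $K\ni v$ with probability $w(K)$. Most of the time nothing is proposed, and we declare at once that $v$ has spin~0. If $K$ is proposed, we ask the same question recursively at each site of its wall, and accept $K$ if none of them is covered. The recursion is subcritical when the expected size of the proposed wall is less than~1.

\subsection{Example: the Ising model at low temperature}

In the Ising model, each edge whose ends agree contributes a factor $\lambda>1$ to the weight. Let 0 stand for plus. If the rim of $K$ is entirely minus and the outside is plus, then reversing every spin in $K$ gains a factor $\lambda$ on each edge leaving~$K$. Hence $w(K)\le\lambda^{-|R(K)|}$. There are only exponentially many droplets around $v$ with a given size of wall (Lemma~\ref{lem:count}), so the probability of making any recursive call tends to~0 as $\lambda\to\infty$. By contrast, the algorithm of~\cite{AJ} must allow for the all-minus boundary condition, and its probability of recursing tends to~1, whatever radius it uses.

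\section{Coexisting phases: our requirements}

A \emph{droplet} is a finite, non-empty, $*$-connected set $K$ whose complement is connected. By Lemma~\ref{lem:wall}, its wall is connected. Droplets are \emph{compatible} if they are pairwise at distance at least~2. A \emph{filling} of $K$ is a configuration in $\Omega_K$ with no spin~0 on $R(K)$. Let $W(K)$ be the total weight of the fillings, so that $w(K)=W(K)/Z(K)$.

\begin{dfn}
A spin system satisfies the \emph{Peierls bound} with constant $\varepsilon$ if $w(K)\le\varepsilon^{|S(K)|}$ for every droplet~$K$. Its \emph{branching rate} is
\[
\alpha=\sup_v\sum_{K\ni v}w(K)\,|S(K)|.
\]
\end{dfn}

\begin{lem}\label{lem:gas}
Let $\Lambda$ be finite with connected complement. Configurations in $\Omega_\Lambda$ correspond bijectively to compatible families of droplets in $\Lambda$, each with a filling. The weight of a configuration is the product of the weights of the fillings.
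\end{lem}

\begin{proof}
Given $\sigma$, let $O\supset\Z^d\setminus\Lambda$ be the infinite connected component of the sites with spin~0. Let $K$ be a $*$-component of $\Z^d\setminus O$. Its wall lies in~$O$. The same is true of the other $*$-components, so the complement of $K$ is connected. A rim site of $K$ has a neighbour in $O$ but is not in $O$, so its spin is not~0.

Conversely, take a compatible family with fillings, and give spin~0 to the uncovered sites. These sites form a connected set, since a path that passes through a droplet can be diverted along its wall, which is connected and uncovered. Their other neighbours are rim sites. So they form the set~$O$, and the family is recovered from the configuration. Finally, no unit cube meets two compatible droplets, so the weights multiply.
\end{proof}

For a set $F$ with finite complement, let $\nu^F$ be the distribution on compatible families of droplets disjoint from $F$ that gives each family the weight $\prod_KW(K)$. Two properties are immediate. Conditioned on $v$ being uncovered, the family has law $\nu^{F\cup\{v\}}$. Conditioned on $K$ being present, the other droplets have law $\nu^{F\cup K\cup S(K)}$.

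\begin{lem}\label{lem:identity}
If the droplet $K$ is disjoint from $F$, then
\[
\nu^F(K\text{ is present})=w(K)\,\nu^F(S(K)\text{ is uncovered}).
\]
\end{lem}

\begin{proof}
Let $Z'$ be the total weight of the families disjoint from $F\cup K\cup S(K)$. The families containing $K$ have total weight $W(K)Z'$. A family leaves $S(K)$ uncovered exactly when it is the union of a family inside $K$ and a family counted by~$Z'$. Since $K$ is disjoint from $F$, every family inside $K$ is allowed. By Lemma~\ref{lem:gas}, these unions have total weight $Z(K)Z'$.
\end{proof}

Note that $w(K)$ does not depend on~$F$. The algorithm only ever conditions on droplets being absent from a region, and so it never meets an unfavourable boundary condition.

\section{The algorithm in detail}

The recursive step is Algorithm~\ref{alg:droplet}. We assume throughout that $\alpha<1$, so the probabilities in its first line sum to less than~1.

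\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\textsc{droplet}(F,v)$}\label{alg:droplet}
\KwIn{A set $F$ of sites that droplets must avoid, and a site $v$.}
\KwOut{The droplet covering $v$, or \textsc{none}.}
Choose $K$ to be each droplet containing $v$ with probability $w(K)$, and \textsc{none} with the remaining probability\;
\lIf{$K=\textsc{none}$ or $K\cap F\ne\emptyset$}{\Return \textsc{none}}
List $S(K)$ as $u_1,\dots,u_s$\;
\For{$j=1,\dots,s$}{
\lIf{$\textsc{droplet}(F\cup\{u_1,\dots,u_{j-1}\},u_j)\ne\textsc{none}$}{\Return \textsc{none}}
}
\Return $K$\;
\end{algorithm}

The sampler keeps a set $F$ of sites whose spins are known. Initially $F$ is empty; to sample from $\mu_\Lambda$ instead, we start with spin~0 on $F=\Z^d\setminus\Lambda$. A query $v\notin F$ is answered by calling $\textsc{droplet}(F,v)$. If the result is \textsc{none}, we give $v$ spin~0 and add it to~$F$. If it is a droplet $K$, we choose a filling with probability proportional to its weight, give spin~0 to $S(K)$, and add $K\cup S(K)$ to~$F$. Nothing else from the recursive calls is kept.

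\subsection{Run-time}

\begin{thm}\label{thm:time}
For all $F$ and $v$, the expected total number of calls generated by $\textsc{droplet}(F,v)$ is at most $1/(1-\alpha)$. There is a constant $C=C(d)$ such that, under the Peierls bound with constant $q^{-C}$, we have $\alpha\le\frac12$ and each query takes expected time $O(1)$, conditionally on any history of the sampler.
\end{thm}

We need to list droplets, and to weigh them, in time exponential in the size of the wall.

\begin{lem}\label{lem:count}
There is $a=a(d)\geq1$ such that at most $a^s$ droplets $K\ni v$ have $|S(K)|=s$, and they can be listed in time $O(a^s)$. Each has $|K|\le s^{d/(d-1)}$.
\end{lem}

\begin{proof}
An axis-parallel line through a site of $K$ meets $S(K)$ on both sides of that site. So each projection of $K$ along an axis has at most $s$ points, and the Loomis--Whitney inequality gives the bound on $|K|$. Moreover the wall, being connected, contains $v+ke_1$ for some $1\le k\le s$. It is the trace of a walk of $2(s-1)$ steps from there, which leaves at most $s(2d)^{2s}$ possibilities. The wall determines $K$ as the $*$-component of $v$ in its complement, and each possibility can be checked in time polynomial in~$s$.
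\end{proof}

The next lemma rests on a standard geometric separator argument (see~\cite{SW}).

\begin{lem}\label{lem:weigh}
If $K$ is a droplet with $|S(K)|=s$, then in time $q^{O(s)}$ we can compute $w(K)$ and sample a filling of $K$. The implied constant depends only on~$d$.
\end{lem}

\begin{proof}
Consider summing the weights over the spins on an arbitrary set of $n$ sites, each with a list of allowed spins, all other spins being fixed. For each direction $i$, let $a_i$ be the least integer such that at least $n/4d$ of the sites have $x_i\le a_i$. Let $b_i$ be the greatest integer such that at least $n/4d$ have $x_i\ge b_i$. The box $\prod_i[a_i,b_i]$ contains more than $n/2$ of the sites, so some interval $[a_i,b_i]$ contains at least $(n/2)^{1/d}$ integers. For one of these integers~$m$, the hyperplane $x_i=m$ contains at most $2n^{1-1/d}$ of the sites. At most $(1-\frac1{4d})n$ sites lie strictly on either side of it, and no unit cube meets both sides.

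Enumerate the spins in the hyperplane and treat the two sides recursively. The time satisfies
\[
T(n)\le q^{2n^{1-1/d}}\Big(2T\big((1-\tfrac1{4d})n\big)+O(n)\Big),
\]
whence $T(n)=q^{O(n^{1-1/d})}$. For $n=|K|$ this is $q^{O(s)}$ by Lemma~\ref{lem:count}. Both $Z(K)$ and $W(K)$ are sums of this kind, and $q|K|$ further sums suffice to sample a filling one site at a time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Whatever has happened before it, a call makes at most $\alpha$ direct recursive calls in expectation. So the expected number of calls at depth $h$ is at most $\alpha^h$, which gives the first claim.

By the two lemmas there is $b=q^{O(1)}$, $b\ge1$, such that in time $O(b^s)$ we can list and weigh all droplets around $v$ with wall size~$s$, fill one of them, and update~$F$. Choose $C$ so that $q^{-C}\le1/(4ab)$ for all $q\geq2$, and put $\delta=aq^{-C}\le1/(4b)$. The droplets around $v$ with wall size $s$ have $\sum_Kw(K)\le\delta^s$. Thus $\alpha\le\sum_ss4^{-s}<\frac12$.

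To carry out line~1, first choose each $s\ge1$ with probability $\delta^s$. Then choose each droplet $K\ni v$ of wall size $s$ with probability $w(K)/\delta^s$. At both stages the remaining probability goes to \textsc{none}. The expected work of a call, excluding its recursive calls, is $O\big(1+\sum_s(\delta b)^s\big)=O(1)$. This holds conditionally on the past, and the expected number of calls is at most~2.
\end{proof}

\subsection{Correctness}

\begin{thm}\label{thm:correct}
Suppose $\alpha<1$. For every finite $\Lambda$ with connected complement, the sampler started from $F=\Z^d\setminus\Lambda$ produces the spins of an exact sample from $\mu_\Lambda$. The limit $\mu$ exists, and the sampler started from $F=\emptyset$ produces the spins of an exact sample from~$\mu$. The queries may be chosen adaptively.
\end{thm}

\begin{proof}
Every call terminates with probability~1, by Theorem~\ref{thm:time}. Let $e\le2$ be the supremum, over all $v$ and all $F$ with finite complement, of
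\[
\sum_{K\ni v}\Big|\Prob[\textsc{droplet}(F,v)=K]-\nu^F(K\text{ is present})\Big|.
\]
Both probabilities vanish if $K$ meets $F$. Otherwise write $F_j=F\cup\{u_1,\dots,u_{j-1}\}$. By the algorithm and by Lemma~\ref{lem:identity}, they are respectively
\[
w(K)\prod_{j=1}^s\Prob[\textsc{droplet}(F_j,u_j)=\textsc{none}]
\quad\text{and}\quad
w(K)\prod_{j=1}^s\nu^{F_j}(u_j\text{ is uncovered}).
\]
Corresponding factors lie in $[0,1]$ and differ by at most~$e$. So the term for $K$ is at most $w(K)|S(K)|e$. Summing gives $e\le\alpha e$, and hence $e=0$.

Under $\mu_\Lambda$, given the results of any queries, the droplets not yet revealed have law $\nu^F$ for the current~$F$, and their fillings are independent. This follows from Lemma~\ref{lem:gas} and the two properties stated after it. As $e=0$, each query is answered with the correct conditional distribution.

Finally, finitely many queries started from $F=\emptyset$ test only finitely many sites for membership of~$F$. With the same random numbers, the run therefore agrees almost surely with the run for every large enough box~$\Lambda$. So the finite-dimensional marginals of $\mu_\Lambda$ converge, and their limits are the output distributions.
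\end{proof}

\begin{cor}\label{cor:general}
For each $d\ge2$ there is a constant $C$ with the following property. If a spin system on $\Z^d$ with $q$ spins satisfies the Peierls bound with constant $q^{-C}$, then $\mu$ has a linear-time perfect sampler. So does $\mu_\Lambda$, uniformly over finite $\Lambda$ with connected complement.
\end{cor}

The sampler returns more than spins. Imagine querying every site. The droplets returned are compatible, so, as in Lemma~\ref{lem:gas}, the uncovered sites form the unique infinite component of spin~0. The droplets are thus determined by~$\sigma$, and $K$ occurs with probability at most $w(K)$. In particular, \emph{one query decides whether $v$ is joined to infinity by a path of spin~0}. This is what we use next.

\section{Up to the critical point}

We now work with the random-cluster model with parameters $0<p<1$ and real $q\ge1$; see~\cite{Gri} for the standard facts used here. A configuration declares each edge open or closed. For a finite edge set $E$ and a configuration $\xi$, the measure $\phi_E^\xi$ keeps $\xi$ outside~$E$. It gives weight $(\frac p{1-p})^{o}q^{k}$ to a configuration with $o$ open edges in $E$ and $k$ clusters meeting the ends of~$E$. Its restriction to $E$ depends on $\xi$ only through which of these ends are joined by open paths outside~$E$, and is stochastically increasing in~$\xi$. Write $\phi^1_E$ and $\phi^0_E$ when $\xi$ is all open or all closed, and $\phi$ for the infinite-volume limit of~$\phi_E^1$.

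Let $L$ be a multiple of~8. To each \emph{index} $x\in\Z^d$ attach three boxes,
\[
P_x=Lx+[-\tfrac L2,\tfrac L2)^d,\qquad Q_x=Lx+[-L,L]^d,\qquad B_x=Lx+[-2L,2L]^d,
\]
which we also regard as subgraphs of the lattice. The boxes $P_x$ partition the sites. Following Pisztora~\cite{Pis}, call $Q_x$ \emph{regular} if the configuration restricted to $Q_x$ has a cluster, the \emph{main cluster}, that touches all $2d$ faces and contains every open path in $Q_x$ of diameter at least $L/2$. Put
\[
\delta_L=\sum_{e\in Q_0}\Big(\phi^1_{B_0}(e\text{ is open})-\phi^0_{B_0}(e\text{ is open})\Big)+\phi(Q_0\text{ is not regular}).
\]

\begin{thm}\label{thm:fk}
There is $\delta^*=\delta^*(d)>0$ with the following property. Suppose that $\delta_L\le\delta^*$ for some~$L$. Then there is an algorithm that answers queries about a single exact sample $\omega$ from~$\phi$. Given a site~$v$, it decides whether the cluster of $v$ is infinite, and returns the cluster if it is finite. Any fixed sequence of $n$ queries takes expected time $O(n)$.
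\end{thm}

We prove this in the rest of the section. First we record how regular boxes screen connections. For a set $D$ of indices, let $P(D)=\bigcup_{x\in D}P_x$ and $Q(D)=\bigcup_{x\in D\cup S(D)}Q_x$. If $x,y$ are neighbours and $Q_x,Q_y$ are both regular, then their main clusters intersect, since each crosses the overlap of the boxes.

\begin{lem}\label{lem:screen}
Let $D$ be finite and $*$-connected, and let $Q_x$ be regular for all $x\in S(D)$.
\begin{enumerate}
\item[(a)] Two sites of $P(D)$ that are joined by an open path are joined by one inside $Q(D)$.
\item[(b)] For $v\in P(D)$, the cluster of $v$ inside $Q(D)$ either is its whole cluster or contains the main cluster of some $Q_x$ with $x\in S(D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Follow an open path from $P(D)$, and record the index $x$ for which the current site is in~$P_x$. This index moves by nearest-neighbour steps. Every edge with an end in $P(D)$ lies in $Q(D)$. An excursion of the index from $D$ stays in one component $H$ of $\Z^d\setminus D$, and begins at some $x\in S(D)\cap H$. If the path leaves $Q(D)$ during the excursion, it first travels from $P_x$ to the boundary of $Q_x$, and so the excursion starts in the main cluster of~$Q_x$. This proves~(b).

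If the excursion later returns to $D$, then by the same argument it ends in the main cluster of some $Q_y$ with $y\in S(D)\cap H$. By Lemma~\ref{lem:wall}, these two main clusters are joined inside $Q(D)$. Replacing every such excursion proves~(a).
\end{proof}

\subsection{Sampling the edges}

The edges are sampled by monotone coupling from the past, much as in~\cite{HS}. An \emph{update at $x$} resamples $B_x$ from $\phi_{B_x}^\omega$, where $\omega$ is the current configuration. It treats the edges in a fixed order, and opens each one if a fresh uniform variable falls below its conditional probability of being open. For fixed uniform variables, this is an increasing function of~$\omega$. Only finitely many thresholds can arise, so the update can be driven by a random variable with finitely many values.

Take independent copies $U_{x,t}$ of this variable for $x\in\Z^d$ and $t\ge0$. \emph{Sweep $t$} updates the indices in lexicographic order, using the variables $U_{x,t}$, and the sweeps take place in the order $\dots,2,1,0$. To give this a meaning we use, for large~$N$, a \emph{reference chain}. It updates only the indices with $|x|\le N$, and begins sweep $N$ with law $\phi^1_{E_N}$, where $E_N=\bigcup_{|x|\le N}B_x$. It has this law at all times.

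To each \emph{cell} $(x,t)$ we attach two processes $\omega^+$ and $\omega^-$. At the start of sweep $t+1$ they are all open and all closed, respectively. They undergo the updates of sweeps $t+1$ and $t$ at indices within distance~4 of~$x$; no other update touches~$B_x$. After each update, the edges outside $B_x$ are reset to open in $\omega^+$ and to closed in~$\omega^-$. By monotonicity, the reference chain lies between them once $N$ is large. Call the cell \emph{good} if, from the start to the end of sweep~$t$, the two processes agree on $Q_x$ and make it regular. Otherwise call it \emph{bad}.

\begin{lem}\label{lem:bad}
A cell is bad with probability at most $(9^d+1)\delta_L$.
\end{lem}

\begin{proof}
Just after the update at $x$ in sweep $t+1$, the process $\omega^+$ has law $\phi^1_{B_x}$. We claim that it remains stochastically below this law. In a later update at~$y$, condition on the new states of the edges in $B_y\setminus B_x$. The edges of $B_y\cap B_x$ are then resampled with a boundary condition no larger than~$\omega^+$. So the update, followed by the reset, is stochastically dominated by resampling from $\phi^{\omega^+}_{B_y\cap B_x}$. That step is monotone and preserves $\phi^1_{B_x}$, which proves the claim. Symmetrically, $\omega^-$ remains stochastically above~$\phi^0_{B_x}$.

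There are $9^d+1$ moments to consider in sweep~$t$. At each, since $\omega^-\le\omega^+$, the probability of a disagreement on $Q_x$ is at most the sum in the definition of~$\delta_L$. If the processes agree and $Q_x$ is not regular, then it is not regular in the reference chain. The probability of this last event tends to $\phi(Q_0\text{ is not regular})$ as $N\to\infty$.
\end{proof}

Call cells $(x,t)$ and $(y,t')$ \emph{linked} if $|x-y|\le7$ and $|t-t'|\le1$. Let $\mathcal C_x$ be the linked component of bad cells containing $(x,0)$, empty if that cell is good. A cell $(x,t)$ depends only on the variables $U_{y,t}$ and $U_{y,t+1}$ with $|y-x|\le4$. So any $m$ cells include $\Omega(m)$ independent ones, while there are $e^{O(m)}$ linked sets of $m$ cells containing $(x,0)$. These constants depend only on~$d$. Taking $\delta^*$ small enough, we obtain
\begin{equation}\label{eq:tail}
\Prob\big[|\mathcal C_x|\ge m\big]\le e^{-m}.
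\end{equation}

\begin{lem}\label{lem:edges}
Almost surely, the final state of the reference chain on $Q_x$ is the same for all large~$N$. It can be computed from the variables $U_{y,t}$ in time polynomial in $1+|\mathcal C_x|$.
\end{lem}

\begin{proof}
If $(y,t)$ is good, its two processes give the state of $Q_y$ throughout sweep $t$ in constant time. We find $\mathcal C_x$ by search, and compute the same information for every $(y,t)\in\mathcal C_x$, in decreasing order of~$t$.

Fix $t$, and let $D$ be a $*$-component of the set of indices within distance~6 of $\{y:(y,t)\in\mathcal C_x\}$. Any bad cell $(y,t)$ with $y\in D\cup S(D)$ belongs to $\mathcal C_x$, and so has $y\in D$. We follow the configuration on $Q(D)$ through sweep~$t$. Only the boxes $Q_y$ of bad cells need attention. The initial state of such a box is known, because $(y,t+1)$ is good or has already been treated.

An update at $z$ affects $Q_y$ only if $|z-y|\le3$. In that case $B_z\subset P(D)$. Also, every index in $S(D)$ is at distance at least~4 from $z$, so its box is disjoint from $B_z$, and stays regular if we close all edges of~$B_z$. By Lemma~\ref{lem:screen}(a), the connections between sites of $B_z$ that use only edges outside $B_z$ can be read from $Q(D)$. This is all we need in order to perform the update.
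\end{proof}

The lemma defines a configuration $\omega$ on the whole lattice. It is the almost sure limit of configurations with laws $\phi^1_{E_N}$, so its law is~$\phi$.

\subsection{Recognising the infinite cluster}

No finite set of edges shows that a cluster is infinite. We therefore generate the variables $V_y=(U_{y,0},U_{y,1})$ in a special way, so that every bad cell $(x,0)$ is signalled by a nearby \emph{flag}, and the flags are independent. This is a local form of the domination theorem of Liggett, Schonmann and Stacey~\cite{LSS}, proved with Beck's device of dangerous values~\cite{Beck}. Put $J=9^d$.

\begin{lem}\label{lem:flags}
Let $0<\eta<1$, and suppose that a cell is bad with probability less than $(\eta/J)^J$. Flag each index independently with probability~$\eta$. The variables $V_y$ can be generated, with their correct joint law, so that $(x,0)$ is good whenever no index within distance~4 of $x$ is flagged. Each $V_y$ is computed in constant time from the flags, and from independent auxiliary variables, at indices within a bounded distance of~$y$.
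\end{lem}

\begin{proof}
Split the indices into $J$ classes by their residues modulo~9, and generate the classes in turn. The cell $(x,0)$ depends on exactly one variable of each class, and each variable affects $J$ such cells. Let $\pi_j(x)$ be the conditional probability that $(x,0)$ is bad, given the variables $V_y$ of the first $j$ classes.

For $y$ in class $j$, call a value of $V_y$ \emph{dangerous} if it would make $\pi_j(x)>(J/\eta)\pi_{j-1}(x)$ for some $x$ with $|x-y|\le4$. By Markov's inequality, given the earlier classes, the dangerous values have total probability $\eta_y\le\eta$. If $y$ is flagged, then with probability $\eta_y/\eta$ draw $V_y$ conditioned to be dangerous. In all other cases draw it conditioned not to be dangerous. Given the earlier classes, the variables of class $j$ are then independent with the correct law.

If there is no flag within distance~4 of $x$, then $\pi_J(x)\le(J/\eta)^J\pi_0(x)<1$. As $\pi_J(x)$ is 0 or~1, the cell is good. Finally, the rule for $V_y$ consults only variables of earlier classes within distance~8, so unwinding it stays within distance~$8J$.
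\end{proof}

Group the indices into \emph{blocks} $9X+[-4,4]^d$, for $X\in\Z^d$. Give block $X$ spin~1 if it contains a flag, and spin~0 otherwise. These spins are independent, and equal~1 with probability $\rho\le J\eta$. They form a spin system with $w(K)=\rho^{|R(K)|}\le\rho^{|S(K)|/3^d}$. Fix $\eta=\eta(d)$ so small that Corollary~\ref{cor:general} applies, and then fix $\delta^*$ so small that Lemma~\ref{lem:flags} and~\eqref{eq:tail} hold.

We sample the block spins with the algorithm of Section~5, and then the flags in each block conditionally on its spin. Of course, independent spins could be sampled directly. The gain is that we also learn the droplet covering each block. All random variables are generated on first use and stored.

\begin{proof}[Proof of Theorem~\ref{thm:fk}]
Call an index $y$ \emph{safe} if every block $Y$ with $|y-9Y|\le8$ is uncovered. A safe index has no flag within distance~4, so $Q_y$ is regular in~$\omega$.

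We claim that the main cluster of such a box belongs to an infinite cluster. Choose $Y$ with $|y-9Y|\le8$, and walk from $y$ to $9Y$ by a shortest path. No new block centre comes within distance~8, so every index on the way is safe. There is an infinite self-avoiding path of uncovered blocks starting at~$Y$, and the indices on the segments between consecutive centres are safe too. Along the resulting path of safe indices, consecutive main clusters intersect. This proves the claim.

Now let $v\in P_x$, and let $X$ be the block containing~$x$. Query $X$ and the blocks at distance~1 from it. Let $K$ be the union of $\{X\}$ and the droplets found. Then $K$ is $*$-connected and $S(K)$ is uncovered. Put
\[
D=\{y:\dist(y,9K)\le8\},
\]
a finite $*$-connected set containing~$x$. Every $y\in S(D)$ is safe. Indeed $\dist(y,9K)=9$, so a block $Y$ with $|y-9Y|\le8$ satisfies $0<\dist(Y,K)\le17/9$, and lies in $S(K)$.

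Compute $\omega$ on $Q(D)$ by Lemma~\ref{lem:edges}, and find the cluster of $v$ there. If it contains the main cluster of some $Q_y$ with $y\in S(D)$, then the cluster of $v$ is infinite, by the claim. If not, we have found the whole cluster, by Lemma~\ref{lem:screen}(b).

It remains to bound the time. Let $r=\max\{|y-x|:y\in D\cup S(D)\}$. A droplet has diameter at most the size of its wall, and so $r$ has an exponential tail. For some constant~$k$, the number of block queries and the number of other operations are both
\[
O\Big(\sum_{y:|y-x|\le r}(1+|\mathcal C_y|)^k\Big).
\]
By~\eqref{eq:tail} and the Cauchy--Schwarz inequality, the expectation of this sum is $O\big(\sum_y\Prob[r\ge|y-x|]^{1/2}\big)=O(1)$. By Theorem~\ref{thm:time}, each block query takes expected time $O(1)$ given everything that precedes it. Summing over the $n$ sites completes the proof.
\end{proof}

The hypothesis on $\delta_L$ was used only to make bad cells unlikely. The probability that a cell is bad is given by a finite computation, so the algorithm can find a suitable $L$ by trying each value in turn. It needs no prior estimate of a correlation length.

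\section{Examples}

\subsection{The Ising and Potts models, and percolation}

The ferromagnetic Potts model has $q\ge2$ colours and a factor $\lambda>1$ for each edge whose ends agree; the Ising model is the case $q=2$. Above a critical value $\lambda_c(d,q)$, the $q$ constant boundary conditions give $q$ different Gibbs measures, the \emph{ordered phases}.

\begin{cor}\label{cor:ising}
Each of the following has a linear-time perfect sampler:
\begin{enumerate}
\item[(a)] the plus and minus phases of the Ising model on $\Z^d$, for all $d\ge2$ and $\lambda>\lambda_c(d,2)$;
\item[(b)] each ordered phase of the Potts model on $\Z^2$, for all $q\ge2$ and $\lambda>1+\sqrt q$;
\item[(c)] the indicator of the infinite cluster of bond percolation on $\Z^d$, for all $d\ge2$ and $p>p_c(d)$.
\end{enumerate}
\end{cor}

\begin{proof}
An ordered phase is obtained from $\phi$, with $p=1-1/\lambda$, by giving the chosen colour to the infinite clusters and an independent uniform colour to each finite cluster~\cite[Theorem~4.91]{Gri}. We store the colour of a finite cluster at its lexicographically least site. Percolation is the case $q=1$. By Theorem~\ref{thm:fk}, it is therefore enough to check that $\delta_L\to0$.

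Let $d\ge3$, $q=2$ and $p>p_c$. Duminil-Copin, Goswami and Raoufi~\cite[Proposition~1.5]{DGR} prove that, in a box of radius $L$, the probabilities under $\phi^1$ and $\phi^0$ that a central edge is open differ by at most $\exp(-c(\log L)^{1+c})$, for some $c>0$. By monotonicity, the sum in $\delta_L$ tends to~0. By results of Pisztora~\cite{Pis} and Bodineau~\cite{Bod}, with probability at least $1-e^{-ck}$ a box of radius $k$ has a cluster that touches all its faces and contains all its open paths of length $k$; see~\cite[(3.1)]{DGR}. Take $k=L/4$. If this event holds for all boxes of radius $k$ in $Q_0$ with centres in $k\Z^d$, then $Q_0$ is regular. For $q=1$ the sum in $\delta_L$ vanishes, and regularity follows in the same way from~\cite{GM,Pis}.

Let $d=2$ and $q\ge1$. When $p>\sqrt q/(1+\sqrt q)$ the dual model is subcritical~\cite{BD}. The probability that a given dual site is joined to distance $k$ is then at most $e^{-ck}$, whatever the boundary condition beyond that distance~\cite[Theorem~1.2]{DRT}. The measures $\phi^0_{B_0}$ and $\phi^1_{B_0}$ can be coupled to agree at $e$ whenever the former has an open circuit around~$e$, so the sum in $\delta_L$ tends to~0. If no dual path of diameter $L/10$ meets $Q_0$, then every horizontal or vertical strip of $Q_0$ of width $L/8$ is crossed lengthwise, and $Q_0$ is regular.
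\end{proof}

Since the sampler of~\cite{BS} is efficient for $\lambda<\lambda_c$, part~(a) leaves only the critical point of the zero-field Ising model. Part~(c) lets us toss, in finite expected time, a coin whose bias is exactly the percolation probability.

\subsection{Pirogov--Sinai phases}

Consider a periodic finite-range Hamiltonian with finitely many periodic ground states that satisfies the Peierls condition, together with a small periodic finite-range perturbation. The phases need not be related by any symmetry; the Blume--Capel model at its triple point is an example. After grouping sites into blocks, the ground states are constant configurations.

A site is \emph{incorrect} if the spins within distance~1 of it do not all agree with one ground state. A \emph{contour} $\gamma$ is a $*$-component of incorrect sites, together with its spins. Each component of its complement is labelled by a ground state. If the exterior has label~0, the \emph{weight} of $\gamma$ is its Boltzmann factor relative to that ground state, multiplied by a ratio for each interior component: the partition function there with its own label, divided by that with label~0. The main estimate of the theory~\cite{Zah,BI} (see also~\cite[Chapter~7]{FV}) is that, if the ground state~0 is stable, all these weights are at most $e^{-\tau|\gamma|}$, where $\tau\to\infty$ as the temperature tends to~0.

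\begin{cor}
At all sufficiently low temperatures, every stable phase of such a model has a linear-time perfect sampler.
\end{cor}

\begin{proof}
In a filling of $K$, each wall site has spin~0 and is at distance~1 from a different spin, so it is incorrect. The wall thus lies in a single contour $\gamma$, whose exterior has label~0. The interior components with other labels lie in~$K$. Erase $\gamma$, and refill these components in all ways allowed by the label~0. The resulting configurations are in $\Omega_K$, and comparing total weights shows that the probability of $\gamma$ under $\mu_K$ is at most its weight. At most $(c_dq)^k$ contours of size $k$ contain a given site, for a constant~$c_d$. Hence $w(K)\le\sum_{k\ge|S(K)|}(c_dqe^{-\tau})^k$, and Corollary~\ref{cor:general} applies once $\tau$ is large.
\end{proof}

\subsection{The hardcore model}

\begin{cor}
For every $d\ge2$ and all sufficiently large fugacities $\lambda$, the even and odd phases of the hardcore model on $\Z^d$ have linear-time perfect samplers.
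\end{cor}

\begin{proof}
We use Dobrushin's shift argument~\cite{Dob}. Group sites into blocks of side~2, and let spin~0 mean that exactly the even sites of the block are occupied. Given a configuration in $\Omega_K$, take the occupied odd sites and their neighbours, and add all finite components of the complement. Call the connected components of the result \emph{odd regions}. They lie in the blocks of $K$, and every edge leaving one goes from a vacant even site to a vacant odd site.

If an odd region $X$ has $k$ boundary edges, then $k/2d$ of them point in each direction, since each of these counts equals the excess of even over odd sites in~$X$. Shift the occupied sites of $X$ by $e_1$, and occupy the $k/2d$ sites $x\in X$ with $x-e_1\notin X$. This gives another independent set, and the map is injective for fixed~$X$. A vacant even site outside all odd regions can simply be occupied. Call these two kinds of object \emph{defects}, with costs $k/2d$ and~1 respectively. The operations do not interfere, so a given set of defects of total cost $m$ occurs with probability at most $\lambda^{-m}$.

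In a filling, every rim block has a vacant even site. Either that site is a defect, or it lies in an odd region that has a boundary edge within the union of this block and a neighbouring block outside~$K$. Writing $s=|S(K)|$, we thus find defects of total cost at least $cs$, each attached to one of $O(s)$ specified sites or edges. At most $c_d^k$ odd regions have $k$ boundary edges including a given one, by the connectivity of minimal cutsets~\cite{Tim}. Here $c>0$ and $c_d$ depend only on~$d$. Therefore
\[
w(K)\le\lambda^{-cs/2}\Big(1+\lambda^{-1/2}+\sum_{k\ge1}c_d^k\lambda^{-k/4d}\Big)^{O(s)},
\]
which is a Peierls bound whose constant tends to~0 as $\lambda\to\infty$.
\end{proof}

\subsection{A system that is hard to sample}

One might hope that a Peierls bound with any constant less than~1 would suffice in Corollary~\ref{cor:general}. It does not, because a rare droplet can hide a hard problem.

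\begin{thm}\label{thm:hard}
Assume the randomised exponential time hypothesis. There is $c>0$ such that the following holds for every $q\ge5$. No randomised Turing machine, given a description of a $q$-spin system on $\Z^2$ that satisfies the Peierls bound with constant $q^{-c}$, samples a given spin exactly in expected time polynomial in the length of the description.
\end{thm}

\begin{proof}
By isolation~\cite{CIKP} and sparsification~\cite{IPZ}, the hypothesis gives $c_0>0$ with the following property. Satisfiability of 3-CNF formulas with $n$ variables, $m$ clauses and at most one solution cannot be decided in randomised time $O(2^{c_0(n+m)})$. Take $c=c_0/10$ and $k=\lfloor\frac12\log_2(q-1)\rfloor$, so that $q\le2^{4k}$.

Given such a formula, split its variables and its clauses into groups of~$k$. Let $K$ be a $\lceil n/k\rceil\times\lceil m/k\rceil$ rectangle. A non-zero spin at $(i,j)\in K$ stores values for the $i$th group of variables. It also stores, for each clause of the $j$th group, whether it is satisfied by the first $i$ groups of variables. Unused bits are fixed. With weights 0 and~1 on unit squares we can forbid everything except the zero configuration and, on $K$, the table of a satisfying assignment.

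Give this table a weight $t$ between $\frac12q^{-cs}$ and $q^{-cs}$, where $s=|S(K)|\le2(n+m)/k+8$. Then $w(K)\le t$ and every other droplet has $w=0$, so the Peierls bound holds. A site of $K$ has non-zero spin with probability $t/(1+t)$ if the formula is satisfiable, and with probability~0 otherwise. So $O(1/t)=O(2^{8c(n+m)})$ samples decide satisfiability, which is a contradiction.
\end{proof}

\section{Future Work}

Neither strong spatial mixing nor uniqueness is necessary for linear-time perfect sampling. We have not found a condition that is both necessary and sufficient, and Theorem~\ref{thm:hard} suggests that one would have to weigh the probability of a rare event against the cost of resolving it. Some more specific questions are the following.

\begin{itemize}
\item Can the critical Ising model on $\Z^3$ be sampled in finite expected time?
\item Does the hardcore model have a linear-time sampler throughout its coexistence regime, away from critical points? It has no random-cluster representation of the kind used in Section~6.
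\item Can the two phases of the Potts model at a first-order transition, or the Dobrushin interface states, be sampled in linear time?
\item Lemma~\ref{lem:weigh} uses the geometry of $\Z^d$. On which other graphs can a droplet be weighed in time exponential in its surface?
\end{itemize}

\end{document}
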